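\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[all]{xy}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}[thm]{Example}
\newtheorem{construction}[thm]{Construction}
\numberwithin{equation}{subsection}

\newcommand{\CC}{\mathbb C}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\FF}{\mathbb F}
\newcommand{\bS}{\mathbb S}
\newcommand{\bT}{\mathbf T}
\newcommand{\bK}{\mathbf K}
\newcommand{\bn}{\mathbf n}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
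\newcommand{\cT}{\mathcal T}
\newcommand{\cV}{\mathcal V}
\newcommand{\sG}{\mathsf G}
\newcommand{\sJ}{\mathsf J}
\newcommand{\sU}{\mathsf U}
\newcommand{\eu}{\mathsf e}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\Coh}{\mathrm{Coh}^{\mathrm b}}
\newcommand{\RM}{\mathbb R\overline{\mathcal M}}
\newcommand{\corr}[1]{\left\langle\!\!\left\langle #1\right\rangle\!\!\right\rangle}

\begin{document}

\title[Coulomb branches and quantum K-theory]{Coulomb Branches, Derived Hecke Correspondences and Quantum K-theory}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a connected reductive group and $X$ a smooth $G$-variety which is projective over a representation $N$. Using derived stacks of stable sections, we attach to every coherent complex on the Braverman--Finkelberg--Nakajima space of triples a family of endofunctors of the equivariant derived category of $X$. On Grothendieck groups these functors give an action of the quantized K-theoretic Coulomb branch algebra of $(G,N)$. Its classical limit is a ring homomorphism to the big equivariant quantum K-theory of $X$. This establishes in K-theory, for all $G$, $N$ and $X$, the action proposed by Teleman for quantum cohomology.
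\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Shift operators go back to Seidel \cite{Sei}. By counting sections of an $X$-bundle over the sphere, he attached to each loop of Hamiltonian diffeomorphisms of $X$ a unit in quantum cohomology. Savelyev \cite{Sav} extended this to families of loops. For the action of an algebraic torus, Okounkov--Pandharipande \cite{OP}, Braverman--Maulik--Okounkov \cite{BMO} and Iritani \cite{Iri} kept track of the rotation of the sphere and obtained difference operators in the equivariant parameters.

Teleman \cite{Tel1,Tel2} proposed that for a non-abelian group $G$ such operators form an action of a Coulomb branch algebra. For compact $X$ this algebra is the equivariant homology of the affine Grassmannian \cite{BFM}. When $X$ is proper over a representation $N$, it is the algebra of Braverman--Finkelberg--Nakajima \cite{BFN}. The action was constructed by Gonz\'alez--Mak--Pomerleano for compact monotone symplectic manifolds and for representations \cite{GMP1,GMP2}, and by Chan--Chan--Lam for semiprojective varieties \cite{CCL}. See \cite{CCCL} for an Iwahori version.

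Both sides have K-theoretic counterparts: the K-theoretic Coulomb branch $\cA(G,N)$ of \cite{BFM,BFN,Tel2}, and the quantum K-theory of Givental and Lee \cite{Giv,Lee}. This paper answers the following question.

\medskip
\emph{Does the K-theoretic Coulomb branch act on the quantum K-theory of an arbitrary $G$-variety?}
\medskip

To our knowledge, two cases were known. For flag varieties, Kato \cite{Kato} proved the conjecture of Lam--Li--Mihalcea--Shimozono \cite{LLMS} which relates the K-homology of the affine Grassmannian to quantum K-theory, and Chow--Leung \cite{CL} reproved it by counting sections. For tori, K-theoretic shift operators on stable maps appear in \cite{QKS}. There are also parallel constructions for quasimaps \cite{Ok,Zhou}, which require a presentation of the target as a GIT quotient.

Let us recall the construction for a torus $T$ acting on a projective variety. A cocharacter $\lambda$ defines an $X$-bundle over $\PP^1$. If $\cM_{\lambda,\beta}$ is the stack of its stable sections of degree $\beta$, with markings over $0$ and $\infty$, one sets
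\begin{equation}\label{eq:abelian}
\bS_\lambda(b)=\sG^{-1}\sum_\beta Q^\beta\,(\ev_\infty)_*\big(\cO^{\mathrm{vir}}_{\cM_{\lambda,\beta}}\otimes\ev_0^*b\big).
\end{equation}
The operator $\sG$ is the quantum metric of Givental--Lee. This correction has no analogue in cohomology.

\subsection{Main results}

Let $G$ be a connected complex reductive group and $N$ a finite-dimensional representation. We write $\cA(G,N)$ for the quantized K-theoretic Coulomb branch. It is a $\ZZ[q^{\pm1}]$-subalgebra of $\cA(G,0)$. The symbol $\{Q,t\}$ denotes a completion in the Novikov and bulk variables, defined in Section \ref{sec:qk}.

\begin{thm}\label{thm:main}
(See Theorem \ref{thm:action}, Corollary \ref{cor:seidel} and Proposition \ref{prop:sharp}.) Let $X$ be a smooth $G$-variety with an equivariant projective morphism $f:X\to N$.
\begin{enumerate}
\item The algebra $\cA(G,N)$ acts on $K_G(X)[q^{\pm1}]\{Q,t\}$, and the action commutes with the quantum connection.
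\item At $q=1$ it acts by quantum multiplication, through a homomorphism of $R(G)$-algebras
\[
\Psi:\cA(G,N)/(q-1)\longrightarrow QK_G(X)
\]
to the big equivariant quantum K-ring.
\item Suppose that a central cocharacter of $G$ acts on $N$ with positive weights. Then the elements of $\cA(G,0)$ which act without denominators for $X=N\times G/B$ are exactly those of $\cA(G,N)$.
\end{enumerate}
\end{thm}

No equivariant parameter is inverted. In (1) and (2) we assume neither that the fixed locus is compact nor that $X$ has a contracting $\CC^*$-action. Taking $N=0$ gives an action of the equivariant K-homology of the affine Grassmannian for every smooth projective $G$-variety.

\medskip

Three difficulties arise in extending (\ref{eq:abelian}). First, elements of $\cA(G,N)$ are coherent sheaves on a singular space $\cR$, closed in a vector bundle $\cT$ over the affine Grassmannian. Such sheaves are not perfect, so their pullbacks to an ordinary moduli stack need not be bounded. Second, the evaluation map at $\infty$ is not proper. Third, the inverse of the metric has to be accounted for. All three are handled by one family of correspondences
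\begin{equation}\label{eq:corr}
\xymatrix{
&\cM(\beta,\bn)\ar[dl]_{(\sigma,\ev_0)}\ar[dr]^{\ev_\infty}&\\
\cT\times[X/G]&&X
}
\end{equation}
in which $\cM(\beta,\bn)$ is the \emph{derived} stack of stable sections of the $X$-bundles obtained by Hecke modification at $0$.

\begin{thm}\label{thm:geom}
(See Proposition \ref{prop:corr}, Corollary \ref{cor:functors} and Theorem \ref{thm:action}.) The map $\sigma$ is quasi-smooth, and $\ev_\infty$ is proper on $\sigma^{-1}(\cR)$. Pullback and pushforward along (\ref{eq:corr}), twisted by a tautological line bundle, define exact functors of equivariant derived categories
\[
\Coh(\cR)\times\Coh(X)\longrightarrow\Coh(X).
\]
The action of Theorem \ref{thm:main} is the one they induce on Grothendieck groups.
\end{thm}

\subsection{Plan of the Paper}

Section \ref{sec:coulomb} recalls the Coulomb branch and its embedding in an algebra of difference operators.

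In Section \ref{sec:hecke} we construct the correspondences (\ref{eq:corr}) and the functors. We use the derived stacks of stable maps of Sch\"urg--To\"en--Vezzosi \cite{STV}, and the method of Mann--Robalo \cite{MR} for lifting quantum K-invariants to functors by pullback and pushforward along such stacks. The observation that the equations of $\cR$ force properness is due to Chan--Chan--Lam \cite{CCL}.

Section \ref{sec:action} proves that we get an action. We first assume that $N$ is contracted by a central cocharacter. Virtual localization then conjugates our operators to explicit difference operators, as in Iritani's treatment of tori in cohomology \cite{Iri}. The identities of quantum K-theory that we need follow from the same computation, by the graph space argument of \cite{GL,IMT}. We then remove the assumption by realizing $X$ as a fibre of a variety which satisfies it.

In Section \ref{sec:compare} we prove part (3) of Theorem \ref{thm:main}, which is modelled on results of \cite{Tel2,CCL} for quantum cohomology. We also compare our operators with (\ref{eq:abelian}).

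\subsection{Future Directions}

We prove that the functors of Theorem \ref{thm:geom} are compatible with convolution only on Grothendieck groups. It would be interesting to find the right statement for the functors themselves. One also expects versions for Iwahori subgroups, as in \cite{CCCL}, and for quantum K-theory with level.

\subsection{Prerequisites}

We work over $\CC$ and use the basic properties of quasi-smooth derived stacks, in particular base change. All functors are derived. We write $G_0^H(Z)$ for the Grothendieck group of $H$-equivariant coherent sheaves on $Z$. For a smooth variety $X$, we write $K_H(X)$ for $G_0^H(X)$ \emph{modulo $\ZZ$-torsion}. The Euler class of a vector bundle is $\eu(V)=\sum_i(-1)^i\Lambda^iV^\vee$, and $\eu(V-V')=\eu(V)/\eu(V')$ when the denominator is invertible.

\section{Coulomb branches}\label{sec:coulomb}

\subsection{The space of triples}

Let $z$ be the coordinate on $\PP^1$. The affine Grassmannian $\Gr$ classifies $G$-torsors $\cP$ on $\PP^1$ with a trivialization over $\PP^1\setminus\{0\}$. The group $H=G\times\CC^*$ acts on it by changing the trivialization and rotating $\PP^1$. We let $q$ be the character of the function $z$. Thus the cotangent lines of $\PP^1$ at $0$ and $\infty$ have characters $q$ and $q^{-1}$.

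Throughout, $Y\subset\Gr$ denotes a reduced closed finite union of $G[[z]]$-orbits. It is projective. For $y\in Y$, the sections of the associated bundle $N_\cP$ over the formal disc at $0$ form a lattice $N_y\subset N((z))$. Choose $m$ such that
\begin{equation}\label{eq:m}
z^mN_y\subset zN[[z]]\qquad\text{for all }y\in Y.
\end{equation}
Let $\cT_Y$ be the vector bundle over $Y$ with fibres $N_y/z^mN_y$. Let $\cR_Y\subset\cT_Y$ be the closed subscheme on which the linear map to $N((z))/N[[z]]$ vanishes. The Coulomb branch is
\[
\cA(G,N)=\varinjlim_Y G_0^H(\cR_Y).
\]
It does not depend on $m$, by homotopy invariance. For the same reason, equivariance for $G[[z]]$ and for $G$ give the same group. It is an algebra under convolution \cite{BFN}, and its unit is the structure sheaf of the fibre over the trivial torsor. Pushforward to $\cT_Y$ followed by the isomorphism $G_0^H(\cT_Y)\simeq G_0^H(Y)$ defines a map $\cA(G,N)\to\cA(G,0)$.

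\subsection{Difference operators}\label{sec:diff}

Fix a maximal torus and a Borel subgroup $T\subset B\subset G$, and let $\Lambda$ be the lattice of cocharacters of $T$. Put $\bT=T\times\CC^*$, let $R=R(\bT)$ be its representation ring, and let $\FF$ be the fraction field of $R$. The $T$-fixed points of $\Gr$ are the points $p_\lambda$, for $\lambda\in\Lambda$. At $p_\lambda$ the lattice of a representation $V=\bigoplus V_\chi$ is $\bigoplus z^{\langle\chi,\lambda\rangle}V_\chi[[z]]$. The fibre of $V_\cP$ at $0$ therefore has character $\tau_\lambda(V)$, where
\[
\tau_\lambda(e^\chi)=q^{\langle\chi,\lambda\rangle}e^\chi,\qquad\tau_\lambda(q)=q.
\]
Let $\cD=\bigoplus_\lambda\FF\,\tau_\lambda$ be the algebra of rational $q$-difference operators.

Thomason's concentration theorem \cite{Tho} says that pushforward from the $\bT$-fixed locus becomes an isomorphism on $G_0^{\bT}$ after tensoring with $\FF$. So the image of $a\in\cA(G,N)$ in $G_0^{\bT}(Y)\otimes_R\FF$ is uniquely a sum $\sum c_\lambda[\cO_{p_\lambda}]$. We put $\rho(a)=\sum c_\lambda\tau_\lambda$. The following is all that we need to know about convolution, apart from the fact that it preserves bounds on supports.

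\begin{thm}[{\cite[\S\S3, 5]{BFN}, \cite[\S8]{FT}}]\label{thm:bfn}
The map $\rho:\cA(G,N)\to\cD$ is an injective ring homomorphism. The ring $\cA(G,N)/(q-1)$ is commutative.
\end{thm}

We will also use leading terms. Suppose that the orbit $\Gr^\lambda$ of $p_\lambda$ is open in $Y$. It is an affine bundle over the flag variety $G\cdot p_\lambda$, and $\cR_Y$ restricts to a vector bundle over it. Writing $W_\lambda$ for the stabilizer of $\lambda$ in the Weyl group, we get an exact sequence
\begin{equation}\label{eq:leading}
G_0^H(\cR_{Y\setminus\Gr^\lambda})\to G_0^H(\cR_Y)\to R^{W_\lambda}\to0.
\end{equation}
If $a$ has leading term $g\in R^{W_\lambda}$, then its image in $\cA(G,0)$ has leading term $gB_\lambda$, where
\[
B_\lambda=\prod_\chi\ \prod_{\langle\chi,\lambda\rangle\le j<0}(1-q^{-j}e^{-\chi})
\]
is the Euler class of $\cT_Y/\cR_Y$ at $p_\lambda$. Here $\chi$ runs over the weights of $N$ with multiplicity. The coefficient of $\tau_\lambda$ in $\rho(a)$ is $gB_\lambda/\eu(T_{p_\lambda}\Gr^\lambda)$.

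\begin{remark}\label{rem:flavour}
Suppose that the actions on $N$ and $X$ extend to a connected reductive group $\widehat G$ containing $G$ as a normal subgroup, with $\widehat G/G$ a torus. The flavour deformation of $\cA(G,N)$ is the subalgebra of $\cA(\widehat G,N)$ supported over the Grassmannian of $G$. So our results include flavour symmetries.
\end{remark}

\section{Derived Hecke correspondences}\label{sec:hecke}

From now on $X$ is a smooth $G$-variety and $f:X\to N$ is an equivariant projective morphism. We fix a $G$-linearized $f$-ample line bundle $\mathcal L$.

\subsection{Stable maps and quantum K-theory}\label{sec:qk}

A map from a complete curve to $[X/G]$ has a degree
\[
\beta\in\Gamma:=\mathrm{Hom}(\mathrm{Pic}^G(X),\ZZ),
\]
and we put $|\beta|=\beta(\mathcal L)$. Fix any finite family $\phi_1,\dots,\phi_k$ of $G$-equivariant perfect complexes on $X$, and variables $t_1,\dots,t_k$. For an abelian group $A$, let $A\{Q,t\}$ be the group of divided power series
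\[
\sum_{\beta\in\Gamma,\ \bn\in\mathbb N^k}a_{\beta,\bn}\,Q^\beta\,\frac{t^\bn}{\bn!},\qquad a_{\beta,\bn}\in A,
\]
such that for each $\bn$ and $c$ only finitely many $a_{\beta,\bn}$ with $|\beta|\le c$ are nonzero. The rotation group acts trivially on $X$, and we set
\[
\bK=K_H(X)\{Q,t\}=K_G(X)[q^{\pm1}]\{Q,t\}.
\]

Let $\RM_{0,r+\bn}(X,d)$ be the derived stack of genus zero stable maps of degree $d\in\Gamma$, with $r$ numbered markings and $n_i$ auxiliary markings of type $i$ \cite{STV}. It is quasi-smooth, and the class of its structure sheaf is Lee's virtual structure sheaf; see \cite{CFK} and \cite[\S4.3]{MR}. Its evaluation maps are proper, because a complete connected curve lies in a fibre of $f$. We write $L_j$ for the cotangent line at the $j$-th marking, and $\phi^\bn$ for the tensor product of the pullbacks of $\phi_i$ at all auxiliary markings of type $i$, for all $i$. Put
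\[
\corr{E}_r=\sum_{d,\bn}Q^d\,\frac{t^\bn}{\bn!}\,(\ev_r)_*(E\otimes\phi^\bn).
\]
For $r=2$ there is no term with $(d,\bn)=(0,0)$. The quantum metric and the quantum product of \cite{Giv,Lee} are
\[
\sG(b)=b+\corr{\ev_1^*b}_2,\qquad b\bullet b'=\sG^{-1}\corr{\ev_1^*b\otimes\ev_2^*b'}_3.
\]
We write $QK_G(X)$ for $K_G(X)\{Q,t\}$ with this product. The product is commutative. It has unit $1$, because the virtual structure sheaf pushes forward to the virtual structure sheaf when a marking is forgotten \cite{Lee}. Associativity in our generality is part of Corollary \ref{cor:seidel}. The quantum connection consists of the operators
\[
\nabla_i=(1-q)\,\partial/\partial t_i+\phi_i\bullet
\]
on $\bK$.

\subsection{The derived stack of stable sections}

\begin{construction}
Let $\mathfrak M_\bn$ be the Artin stack of genus zero prestable curves $C$ with markings $x_0,x_\infty$, with $\bn$ auxiliary markings, and with a map $p:C\to\PP^1$ of degree one such that $p(x_0)=0$ and $p(x_\infty)=\infty$. It is smooth, since $H^1(C,p^*T_{\PP^1}(-x_0-x_\infty))=0$.

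Let $X_\cP\to Y\times\PP^1$ be the $X$-bundle associated with the universal torsor. Over $Y\times\mathfrak M_\bn$ consider the derived stack of sections $u$ of $p^*X_\cP\to C$. We let $\cM_Y(\beta,\bn)$ be the open substack where $u$ has degree $\beta$ and $C\to X_\cP$ is a stable map. The group $H$ acts on it.

Each marking gives a map from $[\cM_Y(\beta,\bn)/H]$ to $[X/H]=[X/G]\times B\CC^*$. Since $\cP$ is trivialized at $\infty$, the map for $x_\infty$ comes from an equivariant map $\ev_\infty:\cM_Y(\beta,\bn)\to X$.

We have $p_*\cO_C\simeq\cO_{\PP^1}$, in families. So the derived stacks of sections of $p^*N_\cP$ over $C$ and of $N_\cP$ over $\PP^1$ coincide, and $f\circ u$ descends to a section $s$ of $N_\cP$. Reducing $s$ modulo $z^m$ defines an equivariant map over $Y$,
\[
\sigma:\cM_Y(\beta,\bn)\longrightarrow\cT_Y.
\]
\end{construction}

\begin{prop}\label{prop:corr}
The following holds:
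\begin{enumerate}
\item For fixed $Y$, $\bn$ and $c$, the union of the $\cM_Y(\beta,\bn)$ with $|\beta|\le c$ is a derived Deligne--Mumford stack of finite type.
\item The maps from $\cM_Y(\beta,\bn)$ to $Y$ and to $\cT_Y$ are quasi-smooth.
\item The restriction of $\ev_\infty$ to $\sigma^{-1}(\cR_Y)$ is proper.
\end{enumerate}
\end{prop}

\begin{proof}
Statements (1) and (3) concern the classical truncation. Let $\cV$ be the scheme of pairs $(y,s)$ with $y\in Y$ and $s\in H^0(\PP^1,N_{\cP_y})$. It is the relative spectrum of the symmetric algebra of a coherent sheaf on $Y$. Pulling back $X_\cP\to N_\cP$ along the universal section gives a projective morphism $\mathcal X\to\cV\times\PP^1$. For $l$ large, $\mathcal L\otimes\cO_{\PP^1}(l)$ is ample on $\mathcal X$ relative to $\cV$. The truncation of $\cM_Y(\beta,\bn)$ is a closed substack of the stack of stable maps to the fibres of $\mathcal X\to\cV$ which have degree $|\beta|+l$ for this line bundle. So the union in (1) is a Deligne--Mumford stack which is proper over $\cV$. This proves (1).

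The tangent complex of $\cM_Y(\beta,\bn)$ relative to $Y\times\mathfrak M_\bn$ is the cohomology on $C$ of the pullback of the vertical tangent bundle of $X_\cP$. It is perfect of amplitude $[0,1]$. As $\mathfrak M_\bn$ is smooth, the map to $Y$ is quasi-smooth. The map $\sigma$ factors as
\[
\cM_Y(\beta,\bn)\to\cM_Y(\beta,\bn)\times_Y\cT_Y\to\cT_Y.
\]
The first arrow is a section of a vector bundle and the second is a base change of the map to $Y$. Both are quasi-smooth, which proves (2).

Let $\cV'\subset\cV$ be the inverse image of $\cR_Y$. It is cut out by linear equations. For $(y,s)\in\cV'$, the section $s$, read in the trivialization, is a map $\PP^1\setminus\{0\}\to N$ with no pole at $0$. It is therefore constant. Hence
\[
\cV'\to Y\times N,\qquad(y,s)\mapsto(y,s(\infty)),
\]
is linear and injective on fibres. The corresponding map of coherent sheaves on $Y$ is then surjective, so this is a closed immersion. It follows that $f\circ\ev_\infty$ is proper on $\sigma^{-1}(\cR_Y)$. Since $f$ is separated, so is $\ev_\infty$.
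\end{proof}

\subsection{Categorified shift operators}\label{sec:functors}

Let $L_\infty$ be the cotangent line at $x_\infty$, and put
\[
\cI=q^{-1}L_\infty^{-1}.
\]
The differential of $p$ at $x_\infty$ identifies $\cI$ with the pullback from $\mathfrak M_\bn$ of the ideal sheaf of a boundary divisor. This is the divisor where $x_\infty$ lies on a component contracted by $p$. The use of such an ideal sheaf to invert the quantum metric appears in \cite{BM}.

For $\cF\in\Coh([\cR_Y/H])$, regarded as a complex on $\cT_Y$, and for $E\in\Coh([X/H])$, define
\begin{equation}\label{eq:functor}
\bS_{\beta,\bn}(\cF,E)=(\ev_\infty)_*\big(\sigma^*\cF\otimes\ev_0^*E\otimes\phi^\bn\otimes\cI\big).
\end{equation}

\begin{cor}\label{cor:functors}
Formula (\ref{eq:functor}) defines a functor to $\Coh([X/H])$, exact in each variable. The sum $\bS=\sum Q^\beta\frac{t^\bn}{\bn!}\bS_{\beta,\bn}$ induces an additive map
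\[
\bS:\cA(G,N)\longrightarrow\mathrm{End}_{\ZZ[q^{\pm1}]\{Q,t\}}(\bK).
\]
\end{cor}

\begin{proof}
A quasi-smooth map has finite Tor-amplitude, so $\sigma^*\cF$ is bounded coherent. The other factors in (\ref{eq:functor}) are perfect, because $X$ is smooth. The support of the product is proper over $X$ by Proposition \ref{prop:corr}(3), so the pushforward is bounded coherent. Proposition \ref{prop:corr}(1) shows that the sum lies in $\bK$ and extends to series. Increasing $m$ does not change $\sigma^*\cF$. If $Y\subset Y'$, then $\cM_Y(\beta,\bn)$ is the derived fibre product $\cM_{Y'}(\beta,\bn)\times_{Y'}Y$, so enlarging $Y$ changes nothing, by base change.
\end{proof}

\begin{remark}\label{rem:torus}
Formula (\ref{eq:functor}) also makes sense when $\cF$ is only $\bT$-equivariant. The result is then $\bT$-equivariant, and its class is $R$-linear in $\cF$. If $Y=\{p_0\}$, then $X_\cP=X\times\PP^1$, and we may take $E$ to be only $\bT$-equivariant as well.
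\end{remark}

\section{The action on quantum K-theory}\label{sec:action}

Until Section \ref{sec:general} we assume the following condition.

\medskip
\noindent(C) \emph{A central cocharacter $\nu$ of $G$ acts on $N$ with positive weights.}
\medskip

\noindent It holds trivially if $N=0$. It implies that $N^T=0$, and hence that $X^T$ is projective.

\subsection{Localized operators}\label{sec:loc}

We let $F$ run over the connected components of $X^T$, with normal bundles $\cN_F$. Put
\[
\bK_{\mathrm{loc}}=\big(K_\bT(X)\otimes_R\FF\big)\{Q,t\}=\Big(\bigoplus_FK(F)\otimes\FF\Big)\{Q,t\},
\]
where the identification is by restriction.

\begin{lem}\label{lem:inj}
The map $\bK\to\bK_{\mathrm{loc}}$ is injective.
\end{lem}

\begin{proof}
We may use rational coefficients. Restriction from $G$ to $T$ is injective, with pushforward along $G/B$ as a left inverse. It remains to show that a class in $K_\bT(X)$ which vanishes on $X^T$ is zero.

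Choose a cocharacter of $T$ which is positive on the weights of $N$ and has fixed locus $X^T$. Every point of $X$ has a limit under it, because $f$ is proper. So $X$ is filtered by its Bia{\l}ynicki-Birula cells, and we argue by induction on the number of cells in an open union $U$ of them. Let $i:Z\to U$ be a closed cell, with fixed component $F$. If a class on $U$ vanishes on $U^T$, then it vanishes on $U\setminus Z$ by induction, so it has the form $i_*b$. Its restriction to $F$ is $b|_F$ times an Euler class which is not a zero divisor. Thus $b|_F=0$, and $b=0$ by homotopy invariance.
\end{proof}

For $\lambda\in\Lambda$, define $\beta_F(\lambda)\in\Gamma$ by $\beta_F(\lambda)(P)=-\langle\chi,\lambda\rangle$, where $\chi$ is the $T$-weight of the line bundle $P$ on $F$. Define also
\begin{equation}\label{eq:delta}
\Delta_F(\lambda)=\eu\Big(\frac{\cN_F-\tau_\lambda\cN_F}{1-q}\Big)\in K(F)\otimes\FF.
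\end{equation}
The argument of $\eu$ is a difference of vector bundles with nonzero $T$-weights, so this is well defined and invertible. We have
\[
\beta_F(\lambda+\mu)=\beta_F(\lambda)+\beta_F(\mu),\qquad\Delta_F(\lambda+\mu)=\Delta_F(\lambda)\,\tau_\lambda\Delta_F(\mu).
\]
Consequently the formula
\begin{equation}\label{eq:sigma}
\big(\Sigma(c\,\tau_\lambda)\,b\big)\big|_F=c\,Q^{\beta_F(\lambda)}\,\Delta_F(\lambda)\,\tau_\lambda(b|_F)
\end{equation}
defines a representation $\Sigma$ of $\cD$ on $\bK_{\mathrm{loc}}$. Here $\tau_\lambda$ acts only on $\FF$. In particular $\Sigma$ commutes with $\partial/\partial t_i$.

We will use virtual localization in the following form \cite{GP,Qu,AKLPR}. Let a torus act on a quasi-smooth Deligne--Mumford stack $M$ whose obstruction theory has a global resolution, as is the case for stacks of stable maps to quasi-projective varieties. Let $i:M^{\mathrm{fix}}\to M$ be the derived fixed locus, and let $N^{\mathrm{vir}}$ be the moving part of the tangent complex. Then, over the fraction field of the representation ring,
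\begin{equation}\label{eq:vloc}
[\cO_M]=i_*\big([\cO_{M^{\mathrm{fix}}}]/\eu(N^{\mathrm{vir}})\big).
\end{equation}
As usual, the torus is replaced by a finite cover when fractional weights occur.

Define $\FF$-linear operators on $\bK_{\mathrm{loc}}$ by
\begin{equation}\label{eq:JU}
\sJ(b)=b+\corr{\frac{\ev_1^*b}{1-qL_2}}_2,\qquad
\sU(b)=b+\corr{\frac{\ev_1^*b\otimes L_2^{-1}}{q-L_1}}_2,
\end{equation}
where the terms are computed on the $T$-fixed loci by (\ref{eq:vloc}). Both operators are invertible, since their leading term is the identity.

We need their behaviour as rational functions of $q$. On a component of the fixed locus, some power $L_j^r$ is a character $e^\chi$ times a line bundle from the projective coarse space. So $L_j^r-e^\chi$ is nilpotent. It follows that $(1-qL_2)^{-1}$ and $(q-L_1)^{-1}$ are regular at $q=0$ and vanish at $q=\infty$. Thus all coefficients of $\sJ$ and $\sU$ are regular at $0$ and at $\infty$, and
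\begin{equation}\label{eq:limits}
\sJ|_{q=0}=\sG,\qquad\sJ|_{q=\infty}=\sU|_{q=\infty}=\mathrm{id}.
\end{equation}

\subsection{The localization formula}

\begin{prop}\label{prop:loc}
For $a\in\cA(G,N)$ and $b\in\bK$ we have, in $\bK_{\mathrm{loc}}$,
\[
\bS(a)\,b=\sU\,\Sigma(\rho(a))\,\sJ\,b.
\]
\end{prop}

\begin{proof}
We may assume that $b\in K_H(X)$. By (C), the $\bT$-fixed points of $\cR_Y$ are the points $(p_\lambda,0)$. Let $\delta_\lambda$ be the skyscraper sheaf at $(p_\lambda,0)$, and let $\cT_\lambda$ be the fibre of $\cT_Y$ over $p_\lambda$. By concentration, $a=\sum a_\lambda[\delta_\lambda]$ in $G_0^\bT(\cR_Y)\otimes_R\FF$. The Koszul resolution in $\cT_\lambda$ gives $\rho(a)=\sum a_\lambda\eu(\cT_\lambda)\tau_\lambda$. By Remark \ref{rem:torus}, it is enough to prove that
\begin{equation}\label{eq:sky}
\bS(\delta_\lambda)\,b=\eu(\cT_\lambda)\,\sU\,\Sigma(\tau_\lambda)\,\sJ\,b.
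\end{equation}

Let $\cM_\lambda$ be the derived fibre of $\cM_Y(\beta,\bn)$ over $p_\lambda$. By base change, $\sigma^*\delta_\lambda$ is the structure sheaf of the derived zero locus $\mathcal Z$ of $\sigma:\cM_\lambda\to\cT_\lambda$. This stack is quasi-smooth. It is also proper: on $\mathcal Z$ the section $s$ is constant, and it vanishes at $0$ by (\ref{eq:m}), so $s=0$. Since $\cT_\lambda$ has no fixed part, $\mathcal Z$ and $\cM_\lambda$ have the same derived fixed locus, and their virtual normal bundles differ by $\cT_\lambda$. We apply (\ref{eq:vloc}) to $\mathcal Z$. This produces the factor $\eu(\cT_\lambda)$, and it remains to add up the contributions of the fixed loci of $\cM_\lambda$.

Over $p_\lambda$ the torsor reduces to $T$, so each $F$ gives a subbundle $F\times\PP^1\subset X_\cP$. The torus $\bT$ acts on the fibre over $\infty$ through $T$. It acts on the fibre over $0$ through the surjection $\bT\to T$ which induces $\tau_\lambda$ on characters. The horizontal component of a fixed stable section is fixed by $T$ and invariant under rotation. So it is a constant section $\{x\}\times\PP^1$ with $x$ in some $F$, and it has degree $\beta_F(\lambda)$.

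All other components and all markings lie over $0$ or $\infty$. They form $T$-fixed points of two stacks
\[
M_0=\RM_{0,2+\bn_0}(X,d_0),\qquad M_\infty=\RM_{0,2+\bn_\infty}(X,d_\infty),
\]
with $\beta=d_0+\beta_F(\lambda)+d_\infty$ and $\bn=\bn_0+\bn_\infty$. On $M_0$ the first marking is $x_0$ and the second is the node. On $M_\infty$ the first marking is the node and the second is $x_\infty$. If one of the pairs $(d,\bn)$ is zero, the corresponding curve is absent. In that case the stack is replaced by $X$ and the terms below involving its cotangent lines are omitted.

The normalization sequence of $C$, together with the two smoothings of nodes, gives the class of the tangent complex along the fixed locus:
\begin{equation}\label{eq:tangent}
\begin{split}
\mathbb T_{\cM_\lambda}={}&\tau_\lambda\big(\mathbb T_{M_0}-T_X+q^{-1}L_2^{-1}\big)\\
&+\big(R\Gamma(\PP^1,T^{\mathrm{vert}})-T_X\big)+\big(\mathbb T_{M_\infty}+qL_1^{-1}\big).
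\end{split}
\end{equation}
The nodes cannot move along $\PP^1$, because $x_0$ and $x_\infty$ must stay over $0$ and $\infty$.

Consider the middle bracket. Along a constant section, the summand of weight $\chi$ in $T^{\mathrm{vert}}$ is twisted by $\cO(-l\cdot0)$, where $l=\langle\chi,\lambda\rangle$. Counting powers of $z$ gives
\[
R\Gamma(\PP^1,\cO(-l\cdot0))-1=\frac{q^l-1}{1-q}.
\]
So the middle bracket equals $(\tau_\lambda\cN_F-\cN_F)/(1-q)$. It has no fixed part, and its inverse Euler class is $\Delta_F(\lambda)$. The smoothing terms have no fixed part either. Gluing therefore identifies the derived fixed locus with the union of the derived fibre products $M_0^T\times_FM_\infty^T$: it is an isomorphism on truncations and on tangent complexes.

By base change we may first push forward from $M_0^T$ to $F$. The first bracket of (\ref{eq:tangent}) and the insertions over $0$ give $\tau_\lambda$ applied to
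\[
\eu(\cN_F)\cdot(\ev_2)_*\Big(\frac{\ev_1^*b\otimes\phi^{\bn_0}}{(1-qL_2)\,\eu(N^{\mathrm{vir}}_{M_0})}\Big).
\]
By (\ref{eq:vloc}) on $M_0$, this expression is the restriction to $F$ of the coefficient of $Q^{d_0}t^{\bn_0}/\bn_0!$ in $\sJ b$. Summing, and including the middle bracket and the degree of the constant section, we obtain the class $b'=\Sigma(\tau_\lambda)\sJ b$.

We now pull $b'$ back to $M_\infty^T$ by $\ev_1$. If the curve over $\infty$ is absent, then $\cI$ is trivial and we get $b'$. Otherwise $\cI=q^{-1}L_2^{-1}$, and together with the smoothing term it contributes
\[
\frac{q^{-1}L_2^{-1}}{1-q^{-1}L_1}=\frac{L_2^{-1}}{q-L_1}.
\]
By (\ref{eq:vloc}) on $M_\infty$, the total is $\sU b'$. The ways of distributing the auxiliary markings are counted by the product of divided powers. This proves (\ref{eq:sky}).
\end{proof}

For projective $X$ the second identity below is due to Givental and Lee \cite{Giv,Lee}. We include a proof because we need it for equivariant algebraic K-theory and non-compact $X$.

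\begin{cor}\label{cor:graph}
We have $\sU=\sJ^{-1}$ and $\nabla_i=\sJ^{-1}\circ(1-q)\,\partial/\partial t_i\circ\sJ$.
\end{cor}

\begin{proof}
Take $Y=\{p_0\}$ and $a=1$. By Remark \ref{rem:torus}, the proof of Proposition \ref{prop:loc} applies to any $b\in K_T(X)$, and such classes span $K_\bT(X)\otimes_R\FF$. It shows that the coefficients of $\sU\sJ b$ lie in $K_T(X)[q^{\pm1}]$. A Laurent polynomial which is regular at $0$ and $\infty$ is constant. Evaluating at $q=\infty$ gives $\sU\sJ b=b$.

Now add one more marking, with insertion $\phi_i\otimes p^*\cO_0$. The class of $\cO_0$ restricts to $1-q$ at $0$ and to zero at $\infty$. The same computation shows that $(1-q)\,\sU\,(\partial\sJ/\partial t_i)\,b$ has Laurent polynomial coefficients. They are regular at $0$. They are also regular at $\infty$, because $\partial\sJ/\partial t_i$ vanishes there. So they are constant, and by (\ref{eq:limits}) the value at $q=0$ is $\sG^{-1}(\partial\sG/\partial t_i)\,b=\phi_i\bullet b$. This is the second identity.
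\end{proof}

Combining the two statements, we obtain
\begin{equation}\label{eq:conj}
\bS(a)=\sJ^{-1}\circ\Sigma(\rho(a))\circ\sJ.
\end{equation}

\begin{remark}
For an equivariant line bundle $P$, let $q^{P}$ be the substitution $Q^\beta\mapsto q^{\beta(P)}Q^\beta$. The definition of $\beta_F(\lambda)$ shows that $P^{-1}q^P$ commutes with $\Sigma$. By (\ref{eq:conj}), the operators $\bS(a)$ commute with $\sJ^{-1}\circ P^{-1}q^P\circ\sJ$. These are the difference operators in the Novikov variables studied in \cite{IMT}.
\end{remark}

\subsection{Construction of the action}\label{sec:general}

We now drop condition (C).

\begin{thm}\label{thm:action}
For all $a,a'\in\cA(G,N)$ the following identities hold on $\bK$:
\[
\bS(1)=\mathrm{id},\qquad\bS(aa')=\bS(a)\bS(a'),\qquad[\bS(a),\nabla_i]=0,\qquad[\nabla_i,\nabla_j]=0.
\]
\end{thm}

\begin{proof}
Suppose first that (C) holds. Both $\rho$ and $\Sigma$ are homomorphisms, and $\Sigma$ commutes with $\partial/\partial t_i$. So the identities follow from (\ref{eq:conj}), Corollary \ref{cor:graph} and Lemma \ref{lem:inj}.

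In general, put $\widetilde G=G\times\CC^*$ and $\widetilde N=N\oplus\CC$. The new factor $\CC^*$ acts on $\widetilde N$ by scaling, and $G$ acts trivially on $\CC$. This pair satisfies (C). Choose an equivariant closed immersion $(f,j):X\to N\times\PP(V)$, and consider
\[
X\times\CC^*\longrightarrow\widetilde N\times\PP(V),\qquad(x,c)\longmapsto\big(cf(x),c,j(x)\big).
\]
This map is $\widetilde G$-equivariant, and it is a closed immersion into the open set $c\ne0$. Let $\widetilde X$ be an equivariant projective resolution of the closure of its image which is an isomorphism over $c\neq0$. Then $\widetilde X$ is projective over $\widetilde N$, and $X$ is the fibre of $c:\widetilde X\to\mathbb A^1$ over $1$. The theorem holds for $\widetilde X$, and we will restrict it to this fibre.

The stack $[X/G]$ is open in the smooth stack $[\widetilde X/\widetilde G]$. So restriction $r$ is surjective on Grothendieck groups and on Picard groups. In particular $\Gamma$ injects into the group of degrees of $\widetilde X$, and we can lift the classes of the $\phi_i$.

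Let $\widetilde\cA\subset\cA(\widetilde G,\widetilde N)$ be the subalgebra supported over the Grassmannian of $G$. Over $Y$, its space of triples is $\cR_Y\times\CC[z]/(z^m)$. Restriction to the slice $\cR_Y\times\{1\}$ defines a map $r:\widetilde\cA\to\cA(G,N)$. This map is surjective. Indeed, by homotopy invariance it is the restriction of equivariant classes from $\cR_Y\times\mathbb A^1$ to the open set $\cR_Y\times\CC^*$. It is also a ring homomorphism, by Theorem \ref{thm:bfn}. Indeed, $\rho(\widetilde\cA)\subset\cD[w^{\pm1}]$, where the character $w$ of the new factor is central, and $r$ corresponds to $w\mapsto1$.

The derived stack of maps from a genus zero curve to $\mathbb A^1$ is $\mathbb A^1$. Therefore the derived fibre of $c\circ\ev_\infty$ over $1$, in the stack of stable sections for $\widetilde X$ over $Y$, is the stack of stable sections for $X$. On this fibre the map to $\cT_Y\times\CC[z]/(z^m)$ is $(\sigma,1)$. The same description of the fibre holds for stable maps. Base change now gives
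\[
r\big(\bS(\tilde a)\,\tilde b\big)=\bS(r\tilde a)\,r\tilde b,\qquad r\circ\sG=\sG\circ r,\qquad r(\tilde b\bullet\tilde b')=r\tilde b\bullet r\tilde b'.
\]
Each coefficient of the four identities, applied to a class in $K_H(X)$, is a finite sum. So they do not depend on the line bundle used to define the completion. They hold for $\widetilde X$, and both maps $r$ are surjective. Hence they hold for $X$.
\end{proof}

\subsection{The classical limit}

Let $\widehat\cA\subset\cA(G,N)\{Q,t\}$ be the subalgebra of series whose coefficients are all supported over a single $Y$. By Proposition \ref{prop:corr}(1), the action extends to $\widehat\cA$. The sequence (\ref{eq:leading}) shows that division by $q-1$ does not enlarge supports. So $[a,a']/(q-1)$ defines a Poisson bracket on the commutative ring $\widehat\cA/(q-1)$.

\begin{cor}\label{cor:seidel}
The product $\bullet$ is associative. The formula $\Psi(a)=\bS(a)(1)|_{q=1}$ defines a homomorphism of $R(G)$-algebras
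\[
\Psi:\widehat\cA/(q-1)\longrightarrow QK_G(X),
\]
and $\bS(a)|_{q=1}$ is quantum multiplication by $\Psi(a)$. The kernel of $\Psi$ is closed under the Poisson bracket.
\end{cor}

\begin{proof}
At $q=1$ the operator $\nabla_i$ becomes $\phi_i\bullet$. We are free to add any class $b$ to the family of the $\phi_i$ and then set its variable to zero. So Theorem \ref{thm:action} shows that all operators $b\bullet$ commute with one another and with $\bS(a)|_{q=1}$. The first property and commutativity imply associativity. The second gives, at $q=1$,
\[
\bS(a)(b)=\bS(a)(b\bullet1)=b\bullet\Psi(a).
\]
Hence $\Psi(aa')=\bS(a)\Psi(a')=\Psi(a)\bullet\Psi(a')$. Linearity over $R(G)$ follows from the projection formula.

If $\Psi(a)=\Psi(a')=0$, then $\bS(a)$ and $\bS(a')$ map $\bK$ into $(q-1)\bK$. Their commutator maps $\bK$ into $(q-1)^2\bK$. As $q-1$ is not a zero divisor on $\bK$, the bracket of $a$ and $a'$ is killed by $\Psi$.
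\end{proof}

\begin{example}
Let $G=\CC^*$ and $X=N=\CC$, with character $x$. Let $a_\pm$ be the structure sheaves of the fibres of $\cR$ over $p_{\pm1}$. Then $\rho(a_+)=\tau_1$ and $\rho(a_-)=(1-qx^{-1})\tau_{-1}$, so $a_+a_-=1-x^{-1}$. At $t=0$ we have $\sJ=\mathrm{id}$ and
\[
\bS(a_+)=Q^{-1}(1-x^{-1})\tau_1,\qquad\bS(a_-)=Q\,\tau_{-1}.
\]
The element $\tau_{-1}$ of $\cA(G,0)$ would act with a pole at $x=q$.
\end{example}

\begin{example}
Let $X=T^*(G/P)$, with its moment map to $N=\mathfrak g^*$ and with scaling as a flavour symmetry. The Coulomb branch is then a form of the spherical double affine Hecke algebra; see \cite{VV,BFN}. By Remark \ref{rem:flavour}, it acts on the quantum K-theory of stable maps to $T^*(G/P)$, in every type.
\end{example}

\section{Sharpness and comparison with earlier operators}\label{sec:compare}

\subsection{Recovering the Coulomb branch from its action}

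Under (C), the right hand side of (\ref{eq:conj}) makes sense on $\bK_{\mathrm{loc}}$ for every $a\in\cA(G,0)$. We show that denominators always appear when $a$ is not in $\cA(G,N)$.

\begin{prop}\label{prop:sharp}
Assume (C), let $X=N\times G/B$, and take $t=0$. An element $a\in\cA(G,0)$ belongs to $\cA(G,N)$ if and only if $\sJ^{-1}\Sigma(\rho(a))\sJ(1)\in\bK$.
\end{prop}

\begin{proof}
The condition is necessary by (\ref{eq:conj}). For the converse, suppose that $a$ is supported on $Y$. We argue by induction on the number of orbits in $Y$. Choose an open orbit $\Gr^\lambda$, and let $g\in R^{W_\lambda}$ be the leading term of $a$. It suffices to show that $B_\lambda$ divides $g$ in $R$. For then (\ref{eq:leading}) provides $a'\in\cA(G,N)$ with leading term $g/B_\lambda$. The difference $a-a'$ satisfies the condition and is supported on $Y\setminus\Gr^\lambda$.

The ring $R$ is factorial, so let $\mathfrak p$ be a prime factor of $B_\lambda$. It divides some $1-q^{-j}e^{-\chi}$ with $\langle\chi,\nu\rangle>0>\langle\chi,\lambda\rangle$. Let $\FF'\subset\FF$ be the subfield generated by the characters of $\bT$ which are trivial on $\nu$. It is stable under every $\tau_\mu$. The prime $\mathfrak p$ is not homogeneous for the grading of $R$ by $\nu$, so it divides no nonzero homogeneous element. Hence $\FF'\subset R_{\mathfrak p}$.

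The fixed points of $X$ are those of $\{0\}\times G/B$, and the matrix of $\sJ$ is the same as for $G/B$. Since $\nu$ acts trivially on $G/B$, this matrix has coefficients in $\FF'$. The hypothesis therefore implies that $\Sigma(\rho(a))\sJ(1)$ has coefficients in $R_{\mathfrak p}$ at each fixed point. Write $\rho(a)=\sum c_\mu\tau_\mu$. By (\ref{eq:delta}) and (\ref{eq:sigma}), the value at $F=(0,B)$ is
\begin{equation}\label{eq:value}
\sum_\mu c_\mu\frac{A_\mu}{B_\mu}\,Q^{\beta_F(\mu)}\,u_\mu,\qquad
A_\mu=\prod_\chi\ \prod_{0\le j<\langle\chi,\mu\rangle}(1-q^{-j}e^{-\chi}).
\end{equation}
Here $A_\mu/B_\mu$ is the contribution of $N$ to $\Delta_F(\mu)$, and $u_\mu$ is the contribution of $G/B$ multiplied by $\tau_\mu(\sJ(1)|_F)$. The series $u_\mu$ has coefficients in $\FF'$. Its constant term is nonzero and its other terms have positive degree.

The map $\mu\mapsto\beta_F(\mu)$ is injective, because every character of $T$ is the weight at $F$ of an equivariant line bundle. Suppose that some $c_\mu A_\mu/B_\mu$ is not in $R_{\mathfrak p}$, and choose such a $\mu$ with $|\beta_F(\mu)|$ minimal. Then the coefficient of $Q^{\beta_F(\mu)}$ in (\ref{eq:value}) is not in $R_{\mathfrak p}$, a contradiction. In particular
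\[
c_\lambda\frac{A_\lambda}{B_\lambda}=\frac{g}{B_\lambda}\cdot\frac{A_\lambda}{\eu(T_{p_\lambda}\Gr^\lambda)}\in R_{\mathfrak p}.
\]
The Euler class is a nonzero element of $\FF'$.

It remains to see that $\mathfrak p$ does not divide $A_\lambda$. Two elements $1-e^\xi$ and $1-e^{\xi'}$ have a common prime factor only if $\xi$ and $\xi'$ are proportional. A weight $\chi'$ occurring in $A_\lambda$ is positive on both $\nu$ and $\lambda$, so it is not proportional to $\chi$. Thus $g/B_\lambda\in R_{\mathfrak p}$ for every $\mathfrak p$, and $B_\lambda$ divides $g$.
\end{proof}

\subsection{Comparison with the operators defined by the quantum metric}

Let $\bS'$ be defined in the same way as $\bS$, but without the line bundle $\cI$ in (\ref{eq:functor}).

\begin{prop}\label{prop:metric}
We have $\bS(a)=\sG^{-1}\circ\bS'(a)$ for all $a\in\cA(G,N)$.
\end{prop}

\begin{proof}
As in the proof of Theorem \ref{thm:action}, we may assume (C). The proof of Proposition \ref{prop:loc} gives $\bS'(a)=\sU'\,\Sigma(\rho(a))\,\sJ$, where
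\[
\sU'(b)=b+\corr{\frac{\ev_1^*b}{1-q^{-1}L_1}}_2.
\]
This operator is regular at $q=\infty$ and equals the identity at $q=0$. The argument of Corollary \ref{cor:graph} shows that $\sU'\sJ$ does not depend on $q$. By (\ref{eq:limits}) it equals $\sG$. The result now follows from (\ref{eq:conj}).
\end{proof}

For a torus acting on a projective variety, Proposition \ref{prop:metric} recovers (\ref{eq:abelian}). For $X=G/P$, it shows that $\Psi$ at $t=0$ is given by the formula that Chow--Leung \cite{CL} use to define their homomorphism. In general it shows that
\[
\bS'(aa')=\bS'(a)\circ\sG^{-1}\circ\bS'(a').
\]
So the untwisted correspondences compose only up to the correction that occurs in the splitting axiom of Givental--Lee, which Mann--Robalo \cite{MR} trace to chains of rational curves at a node. The twist by $\cI$ absorbs this correction.

\end{document}
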